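\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Zl}{\overline{\mathbb{Z}}_\ell}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\sesi}{\mathrm{ss}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
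\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Galois representations and translation of weights]{Galois representations on unitary Shimura varieties, translation of weights and arithmetic inner products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Shimura variety of a hermitian space over any CM field, definite at some real place. We prove that every irreducible Galois representation in a Hecke-isotypic part of its $\ell$-adic cohomology is a constituent of the representation predicted by Langlands. This holds for all signatures, levels, degrees and primes $\ell$, and includes the endoscopic and non-tempered parts. In signature $(n-1,1)$ we also determine the multiplicities. This proves the cohomological hypothesis assumed by Li--Liu in their work on the arithmetic inner product formula and the Beilinson--Bloch conjecture. The proof does not count points. We show that the Eichler--Shimura relation is rigid in generic weights, and pass to all weights by a congruence between Galois--Hecke traces.
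\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gross--Zagier formula \cite{GZ} computes the height of a Heegner point by the derivative of an automorphic $L$-function. Its applications to elliptic curves rest on the theorem of Eichler and Shimura, which identifies that $L$-function with the $L$-function of a piece of the cohomology of the modular curve. The formula has two generalizations to unitary Shimura varieties of signature $(n-1,1)$.
\begin{itemize}
\item The \emph{arithmetic Gan--Gross--Prasad (AGGP) conjecture} \cite{GGP,RSZ} concerns diagonal cycles. Its local ingredients include the arithmetic fundamental lemma of W.~Zhang \cite{AFL} and the arithmetic transfer identities of Z.~Zhang \cite{ZZ}.
\item The \emph{arithmetic inner product formula} concerns Kudla's special cycles. Li--Liu \cite{LL1,LL2} proved it under local assumptions and two global hypotheses.
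\end{itemize}

To connect either formula with the Beilinson--Bloch conjecture, one needs the analog of the theorem of Eichler and Shimura. Its shape is predicted by Langlands and Kottwitz \cite{Ko90}. For the varieties at hand, which are of abelian type, it has been taken as a hypothesis: see \cite[Hypothesis 6.6]{LL1} and \cite[Hypothesis 3.2.10]{LTXZZ}. Raum \cite{Raum} recently proved the other hypothesis of Li--Liu, the modularity of Kudla's generating series, and pointed out that this one remains.

Earlier work follows two routes.
\begin{itemize}
\item One may count points modulo $p$. This was done for various unitary similitude groups by Kottwitz \cite{Ko92}, Shin \cite{Shin11} and Scholze--Shin \cite{SS}, among others. Kisin--Shin--Zhu \cite{KSZ} stabilized the count for Shimura varieties of abelian type. Their formula is used for representations with a Steinberg component in \cite{DHKZ}. The general hypothesis has been expected to follow from it and the full endoscopic classification.
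\item One may exploit the Eichler--Shimura congruence relation, as in Boston--Lenstra--Ribet \cite{BLR}, Nekov\'a\v{r} \cite{Nek} and Fayad--Nekov\'a\v{r} \cite{FN}. This needs conditions on the Galois image or on the weights.
\end{itemize}

Our first goal is to carry out the second route with no such conditions. Our second goal is to deduce the hypothesis of Li--Liu.

\subsection{Galois representations in the cohomology}\label{ss:main}

Let $F/F_0$ be a CM extension with a CM type $\Phi$. Let $V$ be an $F/F_0$-hermitian space of dimension $n\geq 2$ and signature $(n-s_\varphi,s_\varphi)_{\varphi\in\Phi}$. Assume that $V$ is definite at some real place and indefinite at another. Set $G=\Res_{F_0/\BQ}\U(V)$, with the Shimura datum
\[
z\longmapsto\bigl(\mathrm{diag}(1_{n-s_\varphi},(\bar z/z)1_{s_\varphi})\bigr)_{\varphi\in\Phi}.
\]
Let $E\subseteq\BC$ be the compositum of the fields $\varphi(F)$ with $s_\varphi\neq0$. It contains the reflex field. For neat $K\subseteq G(\BA_f)$, the Shimura variety $\Sh_K$ is smooth and projective over $E$.

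Fix any prime $\ell$ and an isomorphism $\iota:\BC\cong\Ql$. For an irreducible admissible representation $\pi$ of $G(\BA_f)$, set
\[
H^i[\pi]=\Hom_{G(\BA_f)}\Bigl(\iota\pi,\ \varinjlim_K H^i(\Sh_{K,\ov E},\Ql)\Bigr).
\]
This is a finite-dimensional representation of the absolute Galois group $\Gamma_E$. Suppose that it is non-zero for some $i$. Then $\pi$ has a base change $\Pi$ to $\GL_n(\BA_F)$, and hence a semisimple Galois representation $\rho_\pi:\Gamma_F\to\GL_n(\Ql)$; see \S\ref{ss:unitary}. Let $\rho_\pi^\varphi$ be its restriction to $\Gamma_E$ along $\varphi$. The representation predicted by Langlands is
\begin{equation}\label{eq:R}
R_\pi=\bigotimes_{s_\varphi\neq0}\bigl(\wedge^{s_\varphi}\rho_\pi^\varphi\bigr)\Bigl(\frac{s_\varphi(s_\varphi-1)}2\Bigr).
\end{equation}

\begin{theorem}\label{thm:A}
For every $\pi$, $i$ and $\iota$, each irreducible subquotient of $H^i[\pi]$ is a constituent of $R_\pi$.
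\end{theorem}

Theorem \ref{thm:general} is a version with coefficients, for more general Shimura varieties of abelian type.

We say that $V$ is \emph{standard} if $s_{\varphi_0}=1$ for one $\varphi_0\in\Phi$ and $s_\varphi=0$ for the others. Then $E=\varphi_0(F)$, which we identify with $F$. Moreover $R_\pi=\rho_\pi$ has Hodge--Tate weights $0,1,\dots,n-1$. Define the Hodge numbers
\[
h^{a,b}(\pi)=\dim\Hom_{G(\BA_f)}\Bigl(\pi,\ \varinjlim_K H^b(\Sh_K(\BC),\Omega^a)\Bigr).
\]

\begin{theorem}\label{thm:B}
Assume that $V$ is standard. For every $\pi$, $i$ and $\iota$, we have
\[
H^i[\pi]^{\sesi}\cong\bigoplus_\sigma\sigma^{\oplus m_i(\sigma)},\qquad m_i(\sigma)=h^{a,i-a}(\pi).
\]
Here $\sigma$ runs over the irreducible constituents of $\rho_\pi$, and $a$ is any Hodge--Tate weight of $\sigma$.
\end{theorem}

\subsection{Arithmetic inner products}

Assume that $V$ is standard and that $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_k$, with all $\Pi_j$ cuspidal and conjugate self-dual. Write $\rho_\pi=\rho_1\oplus\dots\oplus\rho_k$ accordingly. If $H^{n-1}[\pi]\neq0$, Arthur's multiplicity formula singles out an index $j(\pi)$; see \eqref{eq:arthur}.

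\begin{theorem}[Hypothesis 6.6 of \cite{LL1}]\label{thm:C}
In this situation, $H^{n-1}[\pi]^{\sesi}\cong\rho_{j(\pi)}$ for every $\iota$. Moreover, $H^{n-1}[\pi]$ is pure at every finite place not dividing $\ell$, and has the same local $L$-factor there as $\rho_{j(\pi)}$.
\end{theorem}

We do not assume that the $\rho_j$ are irreducible. The case $k=1$ gives \cite[Hypothesis 3.2.10]{LTXZZ} for $F_0\neq\BQ$.

\begin{corollary}\label{cor:D}
Let $\pi_0$ be a cuspidal automorphic representation of $\U(r,r)(\BA_{F_0})$ satisfying \cite[Assumption 1.3]{LL1}, with root number $-1$. In the notation of \cite{LL1}, the following statements hold without Hypotheses 4.5 and 6.6 of that paper.
\begin{enumerate}
\item For test vectors as in \cite[Theorem 1.7]{LL1}, the arithmetic theta lifts satisfy
\[
\bigl\langle\Theta_{\phi_1^\infty}(\varphi_1),\Theta_{\phi_2^\infty}(\varphi_2)\bigr\rangle^\natural
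=\frac{L'(\frac12,\pi_0)}{b_{2r}(0)}\,C_r^{[F_0:\BQ]}\prod_{v<\infty}\mathfrak Z_v^\natural,
\]
where $\mathfrak Z_v^\natural$ are their normalized local doubling zeta integrals.
\item Let $\pi$ be the theta lift of $\pi_0^\infty$. If $L'(\frac12,\pi_0)\neq0$, then
\[
\Hom_{G(\BA_f)}\Bigl(\pi,\ \varinjlim_K\mathrm{CH}^r(\Sh_K)^0_\BC\Bigr)\neq0,
\]
as the Beilinson--Bloch conjecture predicts.
\end{enumerate}
\end{corollary}

The height computation is that of Li--Liu, and the modularity is Raum's. Our contribution to the corollary is Theorem \ref{thm:C}. Remark \ref{rem:inputs} records the automorphic inputs.

\subsection{Rigidity and translation of weights}

The congruence relation shows that every eigenvalue of $g\in\Gamma_E$ on $H^i[\pi]$ is an eigenvalue of $R_\pi(g)$. This does not determine the constituents, even when the Hodge--Tate weights are known.

\begin{example}
Let $H$ be the first cohomology of an elliptic curve over $E$, with complex multiplication not defined over $E$. Let $\epsilon$ be the associated quadratic character. Then $\Sym^2H$ has weights $0,1,2$, and is the sum of $\epsilon\det H$ and an irreducible plane. The character $\det H$ is not a constituent. Yet it has the same weight as $\epsilon\det H$, and $\det H(g)$ is an eigenvalue of $\Sym^2H(g)$ for every $g$.
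\end{example}

In this example one weight is the average of the others. Our proof has three steps.
\begin{enumerate}
\item (Rigidity.) If no Hodge--Tate weight is an average of other weights, the congruence relation does determine the possible constituents. This proves the analog of Theorem \ref{thm:A} for local systems of generic highest weight.
\item (Translation.) On a small level subgroup at $\ell$, a fixed multiple of the trivial character is congruent modulo $\ell^m$ to a signed sum of characters of generic highest weight. The Lefschetz numbers of all integral Galois--Hecke operators satisfy the same congruence. The level is fixed, and no control of torsion in cohomology is needed.
\item (Limit.) The conclusion of the first step can be written as the vanishing of Lefschetz numbers of Cayley--Hamilton expressions. By Chebotarev's theorem, their coefficients are approximated by Hecke operators. So the conclusion survives as $m\to\infty$.
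\end{enumerate}

The first step is close in spirit to the study of monodromy groups in \cite{Nek}. The second combines the non-commutative traces of \cite{SGA} with the character identity behind coherent continuation. The $\ell$-adic variation of Hecke traces with the weight is a familiar idea; see for example \cite{Urban}.

\subsection{Further directions}

We do not prove the AGGP conjecture. For that conjecture, Theorem \ref{thm:C} and the K\"unneth formula identify the Galois representations on the spectral side. All our results concern semisimplifications. In non-standard signatures the Hodge--Tate weights of $R_\pi$ usually have repetitions, and we do not determine the multiplicities.

In \S\ref{s:setup} we collect the known results that we use. Rigidity is proved in \S\ref{s:rigid} and translation in \S\ref{s:translation}. We finish the proofs in \S\ref{s:end}.

\subsection*{Notations and Conventions}
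\begin{itemize}
\item Galois representations are continuous, finite-dimensional over $\Ql$, and unramified almost everywhere. We write $\Frob_w$ for a geometric Frobenius element.
\item Hodge--Tate weights of representations of $\Gamma_E$ are those labelled by the embedding $\iota|_E$. The cyclotomic character has weight $-1$.
\item Congruences modulo $\ell^m$ are taken in $\Zl$.
\item A place of $E$ has \emph{degree one} if it is unramified over $\BQ$ and its residue field is a prime field. These places have density one.
\end{itemize}

\section{Shimura varieties and the congruence relation}\label{s:setup}

\subsection{The set up}

Let $(G,X)$ be a Shimura datum of abelian type. Assume that $G$ is anisotropic over $\BQ$, and that its center is a torus $Z$ with $Z(\BR)$ compact. Let $E\subseteq\BC$ be a finite extension of the reflex field. For neat $K$, the variety $\Sh_K$ is smooth and projective over $E$, of dimension $d$. If $K'\subseteq K$ is open and normal, then $\Sh_{K'}\to\Sh_K$ is a $K/K'$-torsor. The data in \S\ref{ss:main} satisfy these assumptions.

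Fix a Borel pair of $G_\BC$, with Weyl group $W$ and half sum of positive roots $\delta$. A dominant weight $\eta$ gives an irreducible representation $V_\eta$ with character $\chi_\eta$, and an $\ell$-adic local system $\CV_\eta$ on $\Sh_K$. Define $H^i_\eta[\pi]$ as before, with $\CV_\eta$ in place of $\Ql$. Matsushima's formula gives a finite decomposition
\begin{equation}\label{eq:matsushima}
H^i(\Sh_{K,\ov E},\CV_\eta)=\bigoplus_\pi\iota\pi^K\otimes H^i_\eta[\pi].
\end{equation}
We say that $\pi$ \emph{occurs in weight $\eta$} if some $H^i_\eta[\pi]$ is non-zero.

\subsection{The congruence relation}

Let $\mu$ be the Hodge cocharacter, and let $N$ be the size of its Weyl orbit. Let $w$ be a degree one place of $E$, above a prime $p$ at which $K$ is hyperspecial. Blasius--Rogawski \cite[\S6]{BR} define the Hecke polynomial
\[
P_w(T)=T^N-t_wT^{N-1}+\cdots.
\]
Its coefficients lie in the spherical Hecke algebra of $G(\BQ_p)$ over $\BZ[1/p]$. We normalize it for the geometric Frobenius, and write $P_w(\pi,T)\in\Ql[T]$ for its value on $\iota\pi$.

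\begin{theorem}[Daniels--van Hoften--Kim--Zhang {\cite[\S1.4]{DHKZ}}]\label{thm:ES}
Let $K=K_pK^p$ with $K_p$ hyperspecial, $K^p$ sufficiently small and $p\neq\ell$. Then $P_w(\Frob_w)=0$ on $H^i(\Sh_{K,\ov E},\BZ/\ell^m)$ for all $i$ and $m$.
\end{theorem}

Their assumption that $\ell$ is prime to $\#\pi_0(Z)$ is empty here.

\begin{lemma}\label{lem:ES}
For almost all degree one places $w$, every eigenvalue of $\Frob_w$ on $H^i_\eta[\pi]$ is a root of $P_w(\pi,T)$.
\end{lemma}
\begin{proof}
Choose $K$ as in Theorem \ref{thm:ES} with $\pi^K\neq0$. Choose a $K_\ell$-stable lattice $V_\eta^\circ$ in $V_\eta$, over the ring of integers of a finite extension of $\BQ_\ell$. Given $m$, shrink $K$ at $\ell$ to a normal subgroup $K'$ acting trivially on $V_\eta^\circ/\ell^m$. The operator $P_w(\Frob_w)$ acts on the spectral sequence
\[
H^a\bigl(K/K',\,H^b(\Sh_{K',\ov E},\BZ/\ell^m)\otimes V_\eta^\circ/\ell^m\bigr)\Longrightarrow H^{a+b}(\Sh_{K,\ov E},\CV^\circ_\eta/\ell^m).
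\]
It is zero on the left side, where $0\leq b\leq2d$. Hence its $(2d+1)$-th power is zero on the right side. Pass to the limit over $m$ and use \eqref{eq:matsushima}.
\end{proof}

\subsection{Automorphic Galois representations}\label{ss:unitary}

Let $\Omega$ be the Weyl orbit of $\mu$ or of $-\mu$, according to one's sign conventions. The choice plays no role below.

\begin{definition}
We say that \emph{condition} (Gal) holds if, for every $\eta$ and every $\pi$ occurring in weight $\eta$, there is a semisimple representation $R_\pi:\Gamma_E\to\GL_N(\Ql)$ such that:
\begin{enumerate}
\item $\det(T-R_\pi(\Frob_w))=P_w(\pi,T)$ for almost all degree one places $w$;
\item $R_\pi$ is Hodge--Tate, with weights $\frac d2+\langle\lambda,\eta+\delta\rangle$ for $\lambda\in\Omega$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:Gal}
Condition \emph{(Gal)} holds for the data in \S\ref{ss:main}, with $R_\pi$ given by \eqref{eq:R}.
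\end{proposition}
\begin{proof}
This is a combination of known results. The representation $\pi$ has a weak base change $\Pi$ with the corresponding infinitesimal character. It is an isobaric sum of conjugate self-dual discrete automorphic representations. For regular $\eta$ this is due to Labesse \cite{Lab}; for all $\eta$ see \cite{Shin24}.

Apply \cite{CH} to the cuspidal representations underlying these discrete representations \cite{MW}. We obtain a semisimple $n$-dimensional representation of $\Gamma_F$, whose Frobenius eigenvalues at almost all $w$ are $q_w^{(n-1)/2}$ times the Satake parameters of $\Pi_w$. It is Hodge--Tate, with labelled weights $\frac{n-1}2\pm(\eta+\delta)_{\varphi,i}$ for $1\leq i\leq n$. Conjugation by $\mathrm{Gal}(F/F_0)$ inverts the Satake parameters. Of the two conjugate representations, we let $\rho_\pi$ be the one that matches the normalization of $P_w$. It is denoted $\rho_\Pi^c$ in \cite{LL1}.

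The representation of the dual group attached to $\mu$ is $\bigotimes_\varphi\wedge^{s_\varphi}$, up to duality, and $d=\sum_\varphi s_\varphi(n-s_\varphi)$. Both conditions follow for \eqref{eq:R}.
\end{proof}

\begin{remark}\label{rem:inputs}
The proofs of Theorems \ref{thm:A} and \ref{thm:B} use Proposition \ref{prop:Gal} only in regular weights and for the given $\pi$. They use no multiplicity formula. In Theorem \ref{thm:C}, the definition of $j(\pi)$ uses the endoscopic classification \cite{Mok,KMSW}, as does the work of Li--Liu. That classification and \cite{Shin24} rest on the twisted weighted fundamental lemma; see \cite{AGIKMS} and the recent \cite{HD}.
\end{remark}

\section{Rigidity in generic weights}\label{s:rigid}

\begin{definition}
A finite family $(x_i)_{i\in I}$ in a $\BQ$-vector space is \emph{non-averaging} if
\[
\#J\cdot x_i\neq\sum_{j\in J}x_j
\]
for every $i\in I$ and every non-empty $J\subseteq I-\{i\}$. A dominant weight $\eta$ is \emph{generic} if $(\langle\lambda,\eta+\delta\rangle)_{\lambda\in\Omega}$ is non-averaging.
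\end{definition}

The members of a non-averaging family are distinct, and no three of them form an arithmetic progression.

\begin{proposition}\label{prop:rigid}
Let $R$ be a semisimple Hodge--Tate representation of $\Gamma_E$ whose weights are non-averaging. Let $\sigma$ be an irreducible representation of $\Gamma_E$. Assume that for almost all degree one places $w$, every eigenvalue of $\sigma(\Frob_w)$ is an eigenvalue of $R(\Frob_w)$. Then $\sigma$ is a constituent of $R$.
\end{proposition}
\begin{proof}
Let $\CG$ be the Zariski closure of the image of $\Gamma_E$ in $\GL(R)\times\GL(\sigma)$. It is reductive, but possibly disconnected. The condition on eigenvalues says that the characteristic polynomial of $R(g)$, evaluated at $\sigma(g)$, is nilpotent. This is a Zariski closed condition. By Chebotarev's theorem it holds for all $g\in\CG$.

The kernel of $\CG\to\GL(R)$ is therefore a normal unipotent subgroup, so it is trivial. Thus $\CG$ is the algebraic monodromy group of $R$. Let $A$ be a maximal torus of $\CG^\circ$, with normalizer $\mathcal N$ in $\CG$.

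\emph{Step 1: the weights of $A$.} By Sen's theorem \cite{Sen}, after extension of scalars the Lie algebra of $\CG$ contains a semisimple element whose eigenvalues on $R$ are the Hodge--Tate weights. It is conjugate into the Lie algebra of $A$. Hence the weights of $A$ on $R$ form a non-averaging set $\Lambda$, and the weight spaces $R_\lambda$ are lines.

If $\nu$ is a weight of $\sigma$, then $\prod_{\lambda\in\Lambda}(\nu(t)-\lambda(t))=0$ for all $t\in A$. As $A$ is irreducible, $\nu\in\Lambda$. Put $m_\lambda=\dim\sigma_\lambda$.

\emph{Step 2: orbits.} Write $R=\bigoplus_jR_j$ with $R_j$ irreducible. We claim that the weights of each $R_j$ form one $\mathcal N$-orbit.

Suppose that $\langle\lambda,\alpha^\vee\rangle\geq2$ for some $\lambda\in\Lambda$ and some root $\alpha$ of $\CG^\circ$. Then $\lambda$, $\lambda-\alpha$ and $\lambda-2\alpha$ lie in $\Lambda$, which is impossible. So every irreducible $\CG^\circ$-constituent of $R$ is minuscule, and its weights form one Weyl orbit. The claim follows from Clifford's theorem and the equality $\CG=\mathcal N\CG^\circ$. In particular, $m_\lambda$ takes a constant value $m_j$ on the weights of $R_j$.

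\emph{Step 3: traces on $\mathcal N$.} An element $g\in\mathcal N$ permutes $\Lambda$. For a cycle $c$ of this permutation, $g^{\#c}$ acts on $\bigoplus_{\lambda\in c}R_\lambda$ by a scalar $a_c$. Put $\lambda_c=\sum_{\lambda\in c}\lambda$. For $t\in A$ we have
\[
\det(T-R(gt))=\prod_c\bigl(T^{\#c}-a_c\lambda_c(t)\bigr).
\]
Let $\lambda\in\Lambda$ be fixed by $g$, and let $b$ be an eigenvalue of $g$ on $\sigma_\lambda$. Then $b\lambda(t)$ is an eigenvalue of $\sigma(gt)$. Therefore
\[
\prod_c\bigl(b^{\#c}\lambda(t)^{\#c}-a_c\lambda_c(t)\bigr)=0\qquad\text{for all }t\in A.
\]
One factor vanishes identically. For that cycle, $\#c\cdot\lambda=\lambda_c$ and $b^{\#c}=a_c$. A cycle other than $\{\lambda\}$ does not contain $\lambda$, so the non-averaging property forces $c=\{\lambda\}$. Hence $b=a_{\{\lambda\}}$.

Only the fixed weights contribute to the trace of $g$. We obtain
\[
\tr\sigma(g)=\sum_{g\lambda=\lambda}m_\lambda a_{\{\lambda\}}=\sum_jm_j\tr R_j(g).
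\]

\emph{Step 4: conclusion.} Every semisimple element of $\CG$ normalizes a maximal torus of $\CG^\circ$ \cite[Theorem 7.5]{Steinberg}, and so is conjugate into $\mathcal N$. Traces depend only on semisimple parts. Thus $\sigma$ and $\bigoplus_jR_j^{\oplus m_j}$ have the same character, and they are isomorphic.
\end{proof}

\begin{corollary}\label{cor:generic}
Assume \emph{(Gal)}. If $\eta$ is generic, every irreducible subquotient of $H^i_\eta[\pi]$ is a constituent of $R_\pi$.
\end{corollary}
\begin{proof}
Combine Lemma \ref{lem:ES} and Proposition \ref{prop:rigid}.
\end{proof}

\section{Translation of weights}\label{s:translation}

Fix a neat level $K=K_\ell K^\ell$. Assume that $K_\ell$ lies in $1+\ell M_k(\BZ_\ell)$ under some faithful representation $G_{\BQ_\ell}\to\GL_k$. Let $S\ni\ell$ be a finite set of primes outside which $K$ is hyperspecial. Let $\CO$ be the ring of integers of a finite extension $L\subseteq\Ql$ of $\BQ_\ell$ that splits $G$. Let $\BT$ be the spherical Hecke algebra away from $S$, with coefficients in $\CO$.

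For $u$ in the abstract group ring $\BT[\Gamma_E]$, define the \emph{Lefschetz number}
\[
\Tr_\eta(u)=\sum_i(-1)^i\tr\bigl(u\mid H^i(\Sh_{K,\ov E},\CV_\eta)\bigr)\in\CO.
\]

\subsection{Congruences between Lefschetz numbers}

\begin{proposition}\label{prop:cong}
Let $n_\eta$ be integers, almost all zero. Assume that $\sum_\eta n_\eta\chi_\eta(x)\equiv0\pmod{\ell^m}$ for all $x\in K_\ell$. Then
\[
\sum_\eta n_\eta\Tr_\eta(u)\equiv0\pmod{\ell^m}\qquad\text{for all }u\in\BT[\Gamma_E].
\]
\end{proposition}
\begin{proof}
By linearity we may assume that $u=fg$, where $f$ is a double coset and $g\in\Gamma_E$. Put $\CO_m=\CO/\ell^m$. For each $\eta$ in the sum, choose a $K_\ell$-stable $\CO$-lattice $V^\circ_\eta$. Choose an open normal subgroup $K'_\ell\subseteq K_\ell$ acting trivially on all $V^\circ_\eta/\ell^m$. Put $\Delta=K_\ell/K_\ell'$, and let $q:\Sh_{K'_\ell K^\ell}\to\Sh_K$ be the associated $\Delta$-torsor.

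The sheaf $q_*\CO_m$ is locally free of rank one over $\CO_m[\Delta]$. By \cite[\S4]{SGA}, the complex $C=R\Gamma(\Sh_{K,\ov E},q_*\CO_m)$ is perfect over $\CO_m[\Delta]$, and
\begin{equation}\label{eq:projection}
R\Gamma(\Sh_{K,\ov E},\CV_\eta^\circ/\ell^m)\cong C\otimes^{\mathbb L}_{\CO_m[\Delta]}V^\circ_\eta/\ell^m.
\end{equation}
The torsor is defined over $E$, and is equivariant for Hecke correspondences away from $\ell$. Hence $u$ defines an endomorphism $u_C$ of $C$ in the derived category of $\CO_m[\Delta]$-modules. It does not depend on $\eta$, and $u$ acts on \eqref{eq:projection} by $u_C\otimes1$.

Represent $u_C$ by an endomorphism of a bounded complex of finitely generated projective modules. Its non-commutative trace lies in $\CO_m[\Delta]$ modulo additive commutators. Write it as $\sum_xa_x[x]$, where $x$ runs over the conjugacy classes of $\Delta$. Then the trace of $u_C\otimes1$ is $\sum_xa_x\chi_\eta(x)\in\CO_m$. Indeed, this is immediate for a matrix acting on a free module, and it follows for projective modules by adding a complement.

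The left side of \eqref{eq:projection} is the reduction of the perfect $\CO$-complex $R\Gamma(\Sh_{K,\ov E},\CV_\eta^\circ)$. Therefore
\[
\Tr_\eta(u)\equiv\sum_xa_x\chi_\eta(x)\pmod{\ell^m}.
\]
Multiply by $n_\eta$ and sum.
\end{proof}

\subsection{Approximation by generic weights}

\begin{theorem}\label{thm:translation}
Let $\xi$ be a dominant weight. For every sufficiently large $m$, there are regular generic dominant weights $\eta_{m,s}$, indexed by $s\in W$, such that
\[
\#W\cdot\Tr_\xi(u)\equiv\sum_{s\in W}\sgn(s)\Tr_{\eta_{m,s}}(u)\pmod{\ell^m}
\]
for all $u\in\BT[\Gamma_E]$.
\end{theorem}
\begin{proof}
The orbit $\Omega$ lies on a sphere for a $W$-invariant Euclidean norm. By strict convexity, the coweights
\[
\#J\cdot\lambda-\sum_{\lambda'\in J}\lambda',\qquad\lambda\in\Omega,\quad\emptyset\neq J\subseteq\Omega-\{\lambda\},
\]
are all non-zero. Choose a regular dominant weight $\nu$ that is orthogonal to none of them, and put
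\[
\eta_{m,s}=\ell^m\nu+s(\xi+\delta)-\delta.
\]
For large $m$, these weights are dominant, regular and generic.

Write $D(\kappa)=\sum_{s\in W}\sgn(s)e^{s\kappa}$ and $\psi_m=\sum_{s\in W}e^{\ell^ms\nu}$. Reindexing the double sum gives
\[
\psi_mD(\xi+\delta)=\sum_{s\in W}\sgn(s)D\bigl(\ell^m\nu+s(\xi+\delta)\bigr).
\]
By Weyl's character formula,
\[
\psi_m\chi_\xi=\sum_{s\in W}\sgn(s)\chi_{\eta_{m,s}}.
\]

Let $x\in K_\ell$, and conjugate its semisimple part to an element $t$ of the maximal torus. The weights of a faithful representation generate the character lattice. So every character takes at $t$ a value congruent to $1$ modulo $\ell$, and its $\ell^m$-th power is congruent to $1$ modulo $\ell^m$. Thus $\psi_m(x)\equiv\#W\pmod{\ell^m}$. Now apply Proposition \ref{prop:cong}.
\end{proof}

The congruence is uniform in $u$. In the next section, $u$ will depend on $m$.

\section{The end of the proof}\label{s:end}

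\subsection{Passage to the limit}

\begin{theorem}\label{thm:general}
Let $(G,X)$ and $E$ be as in \S\ref{s:setup}, and assume \emph{(Gal)}. Let $K$ and $\BT$ be as in \S\ref{s:translation}. Let $\pi$ occur in weight $\xi$, with $\pi^K\neq0$, and let $\theta$ be the character of $\BT$ on $\iota\pi^K$. Denote by $H^i_\theta$ the $\theta$-eigenspace of $H^i(\Sh_{K,\ov E},\CV_\xi)$. Then the virtual representation $\sum_i(-1)^i[H^i_\theta]$ is an integral combination of constituents of $R_\pi$.
\end{theorem}
\begin{proof}
Let $\sigma$ be an irreducible subquotient of some $H^i_\theta$ that is not a constituent of $R_\pi$. Let $n_\sigma$ be its multiplicity in the virtual representation. We must show that $n_\sigma=0$.

\emph{Step 1: choices independent of $m$.} Enlarge $L$ so that all Hecke eigensystems in weight $\xi$ and level $K$ are defined over $L$. Do the same for the irreducible subquotients of $R_\pi$ and of the $H^i_\theta$.

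By Jacobson's density theorem, there is $r\in\CO[\Gamma_E]$ that acts on $\sigma$ by a scalar $a\neq0$, and by zero on all of these subquotients not isomorphic to $\sigma$. In particular $R_\pi(r)=0$. Choose $f\in\BT$ with $\theta(f)\neq0$ that vanishes on all other eigensystems in weight $\xi$ and level $K$.

By Newton's identities, there are $g_1,\dots,g_h\in\Gamma_E$ and a polynomial $Q\in\CO[Y_1,\dots,Y_h,T]$ such that
\begin{equation}\label{eq:newton}
N!\det(T-R(r))=Q\bigl(\tr R(g_1),\dots,\tr R(g_h),T\bigr)
\end{equation}
for every $N$-dimensional representation $R$ of $\Gamma_E$.

\emph{Step 2: the test operator.} Fix a large $m$, and take the weights $\eta_{m,s}$ of Theorem \ref{thm:translation}. Let $\mathcal P_m$ consist of $\pi$ and of all $\pi'$ with $\pi'^K\neq0$ that occur in one of these weights. It is a finite set.

Apply Chebotarev's theorem to $\bigoplus_{\pi'\in\mathcal P_m}R_{\pi'}$. We find degree one places $w_1,\dots,w_h$ away from $S$ such that the eigenvalue of $t_{w_j}$ on $\iota\pi'$ satisfies
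\begin{equation}\label{eq:chebotarev}
t_{w_j}(\pi')=\tr R_{\pi'}(\Frob_{w_j})\equiv\tr R_{\pi'}(g_j)\pmod{\ell^m}
\end{equation}
for all $j$ and all $\pi'\in\mathcal P_m$. Define
\[
u_m=f\cdot Q(t_{w_1},\dots,t_{w_h},r)\in\BT[\Gamma_E].
\]

\emph{Step 3: its Lefschetz numbers.} All eigenvalues of $\BT$, and all traces of powers of $r$, lie in $\Zl$. So we may substitute the congruences \eqref{eq:chebotarev} when computing traces.

Let $\eta=\eta_{m,s}$, and let $\pi'\in\mathcal P_m$ occur in weight $\eta$. Let $P'$ be the characteristic polynomial of $R_{\pi'}(r)$. By \eqref{eq:newton} and \eqref{eq:chebotarev}, the trace of $u_m$ on $\iota\pi'^K\otimes H^i_\eta[\pi']$ is congruent to
\[
N!\,f(\pi')\,\dim\pi'^K\cdot\tr\bigl(P'(r)\mid H^i_\eta[\pi']\bigr).
\]
By the Cayley--Hamilton theorem, $P'(r)$ kills $R_{\pi'}$. By Corollary \ref{cor:generic}, it kills every irreducible subquotient of $H^i_\eta[\pi']$. So this expression is zero, and
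\[
\Tr_{\eta_{m,s}}(u_m)\equiv0\pmod{\ell^m}\qquad\text{for all }s\in W.
\]

In weight $\xi$, the factor $f$ leaves only the $\theta$-eigenspace. The characteristic polynomial of $R_\pi(r)$ is $T^N$. Hence, modulo $\ell^m$,
\[
\Tr_\xi(u_m)\equiv N!\,\theta(f)\sum_i(-1)^i\tr(r^N\mid H^i_\theta)=N!\,\theta(f)\,a^N\,n_\sigma\dim\sigma.
\]

Theorem \ref{thm:translation} now gives
\[
\#W\cdot N!\,\theta(f)\,a^N\,n_\sigma\dim\sigma\equiv0\pmod{\ell^m}.
\]
The left side does not depend on $m$. It is therefore zero, and $n_\sigma=0$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose $K$ as in \S\ref{s:translation} with $\pi^K\neq0$. By Proposition \ref{prop:Gal}, we may apply Theorem \ref{thm:general} with $\xi=0$. By \cite{Weil}, the representation $H^i_\theta$ is pure of weight $i$ at almost all places. So different degrees have no common subquotient, and nothing cancels in $\sum_i(-1)^i[H^i_\theta]$. Every irreducible subquotient of $H^i_\theta$ is thus a constituent of $R_\pi$. By \eqref{eq:matsushima}, $H^i[\pi]$ is a direct summand of $H^i_\theta$.
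\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A}, we have $H^i[\pi]^\sesi\cong\bigoplus_\sigma\sigma^{\oplus m_i(\sigma)}$ for some integers $m_i(\sigma)$. The weights of $\rho_\pi$ are distinct, so its constituents have disjoint sets of weights. Hence a weight $a$ of $\sigma$ has multiplicity $m_i(\sigma)$ in $H^i[\pi]$. The Hodge--Tate decomposition \cite{Faltings} is Hecke-equivariant, so this multiplicity also equals $h^{a,i-a}(\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Arthur's multiplicity formula \cite{Mok,KMSW} has the following consequence, as in \cite[Lemma 3.15]{LL1}. If $H^{n-1}[\pi]\neq0$, there is a unique index $j=j(\pi)$ such that
\begin{equation}\label{eq:arthur}
h^{a,n-1-a}(\pi)=\begin{cases}1&\text{if $a$ is a Hodge--Tate weight of $\rho_j$},\\0&\text{otherwise}.\end{cases}
\end{equation}
By Theorem \ref{thm:B}, each constituent of $\rho_j$ occurs once in $H^{n-1}[\pi]$, and nothing else occurs. This is the first assertion.

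Let $w\nmid\ell$ be a finite place. By \cite{Caraiani}, the Weil--Deligne representation of $\rho_j$ at $w$ is pure of weight $n-1$. Purity of a given weight passes to direct summands and to extensions. So $H^{n-1}[\pi]$ is pure at $w$. A pure Frobenius-semisimple Weil--Deligne representation is determined by its semisimplification \cite[Lemma 1.4]{TY}. The local $L$-factors therefore agree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Assumption 1.3 of \cite{LL1} forces $F_0\neq\BQ$. So the Shimura varieties there come from standard hermitian spaces in our sense. The two assertions are \cite[Theorem 1.7]{LL1}, which assumes Hypotheses 4.5 and 6.6 of that paper. The first hypothesis is \cite[Corollary B]{Raum}. The second is Theorem \ref{thm:C}.
\end{proof}

\end{document}
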